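# Linear growth of the number of solvable number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of solvable degree $n$ extensions of a number field with discriminant at most $X$ is $cX+o(X)$, where $c>0$ exactly when $n$ is divisible by $2$ or $3$. We prove Malle's conjecture for every solvable permutation group containing a transposition. The starting point is an idea of Klüners, which we use to show that $O(\Delta^{1/2+\epsilon})$ solvable fields of a given degree have discriminant $\Delta$. All results are unconditional.

## 1. Introduction

All fields lie in a fixed $\overline{\mathbb Q}$. Write $D_K$ for the absolute discriminant of $K$ and $D_{K/k}$ for the norm of the relative discriminant. The *group* of $K/k$ is the Galois group of its normal closure, as a permutation group of degree $[K:k]$. We call $K/k$ solvable, or primitive, if its group is. Let $N_{k,G}(X)$ count the extensions with group $G$ and $D_{K/k}\le X$.

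A folklore conjecture, often attributed to Linnik, says that the number of degree $n$ extensions grows linearly in $X$. Malle [Ma] predicts more precisely that $N_{k,G}(X)\sim cX$ with $c>0$ if $G$ contains a transposition, and that all other groups contribute $o(X)$. We prove these predictions of Malle for all solvable groups.

### Previous results

* The folklore conjecture is known for $n\le5$, by work of Davenport–Heilbronn, Datskovsky–Wright, Cohen–Diaz y Diaz–Olivier, Bhargava, and Bhargava–Shankar–Wang; see [BSW, LO].
* The best upper bound valid for all solvable groups was $N_{k,G}(X)\ll X^{14}$, due to Lemke Oliver [LO]. Alberts [Al] gave exponents depending on $G$. His method reaches $X^{1+\epsilon}$ for all solvable $G$ if one assumes the conjecture on $\ell$-torsion in class groups.
* The solvable transitive groups with a transposition are the groups $S_m\wr B$ with $m\in\{2,3,4\}$ and $B$ solvable. Klüners [K2] treated $m=2$, and Alberts, Lemke Oliver, Wang and Wood [ALWW] treated $m=2,3$. These results need upper bounds for $N_{k,B}$ that were not known for general solvable $B$. To my knowledge no case with $m=4$ and $B\ne1$ was known, not even $S_4\wr C_2$.

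### New results

For $m=2,3,4$, the limit $c_m(F)=\lim N_{F,S_m}(X)/X$ exists and is positive [DW, BSW].

**Theorem 1.** *Let $k$ be a number field and $n\ge2$. The number of solvable extensions $K/k$ of degree $n$ with $D_{K/k}\le X$ is $c_{k,n}X+o(X)$, where*
$$c_{k,n}=\sum_{\substack{m\in\{2,3,4\}\\ m\mid n}}\ \sum_{\substack{F/k\ \mathrm{solvable}\\ [F:k]=n/m}}\frac{c_m(F)}{D_{F/k}^{\,m}}<\infty .$$
*If $\gcd(n,6)>1$, then $c_{k,n}>0$. Otherwise the count is $O(X^{1-\delta})$ for some $\delta>0$.*

**Theorem 2.** *Let $k$ be a number field and $G$ a solvable transitive group containing a transposition. Then $N_{k,G}(X)\sim c(k,G)X$ with $c(k,G)>0$.*

For example, every imprimitive group of degree $8$ is solvable, so the number of imprimitive octic fields is asymptotic to $cX$. We make no claim about the nonsolvable part of the folklore conjecture.

The proofs rest on two estimates that are uniform in the base field.

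**Theorem 3.** *Let $F$ be a number field of degree $d$. The number of solvable extensions $K/F$ of degree $n$ with $D_K=\Delta$ is $O_{d,n,\epsilon}\big(\Delta^\epsilon(\Delta/D_F)^{1/2}\big)$.*

For $F=\mathbb Q$ and $n=4$ this is Klüners's theorem [K1]. The conjectured bound $O(\Delta^\epsilon)$ is known for nilpotent groups [KW].

Let $P_m(F,Z)$ count the primitive solvable extensions $K/F$ of degree $m$ with $D_{K/F}\le Z$.

**Theorem 4.** *If $F$ has degree $d$, then $P_4(F,Z)\ll_{d,\epsilon}D_F^{\,3-1/(12d)+\epsilon}Z$ for all $Z\ge1$.*

Lemke Oliver, Wang and Wood [LWW] proved a bound of this kind for $S_3$ and asked about other nonabelian groups. Theorem 4 answers their question for $S_4$. We need the exponent of $D_F$ to be strictly less than $3$.

### The idea

An $S_4$-field is built from a $3$-torsion class of a quadratic field and a $2$-torsion class of a cubic field. Using a theorem of Gerth, Klüners [K1] observed that both torsion groups are accounted for by the class group of the cubic field. Their *product* is therefore bounded by a single class number.

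Lemma 3.1 states this principle for Galois modules, and an induction then gives Theorem 3. The same principle proves Theorem 4 for $Z$ up to slightly more than $D_F^3$. A count of points on conics takes over at that point, and geometry of numbers handles very large $Z$. Finally we sum over towers, as in [K2, ALWW].

## 2. Notation and quoted results

In §§2–6, $F$ has degree $d$, and
$$D=D_F,\qquad q=D^{1/2}.$$
Implied constants depend only on $\epsilon$ and on the degrees and group orders involved, never on $F$ itself. The value of $\epsilon$ may change from line to line. We freely use divisor bounds; for instance, $O(N^\epsilon)$ ideals have norm $N$.

The index of a permutation is its degree minus its number of cycles. Let $a(G)$ be the least index of a nonidentity element of $G$. For an étale algebra of degree $n$, the discriminant exponent at a prime not dividing $n!$ is the index of a generator of inertia. At the other primes it is $O(1)$.

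We use the following known results.

**(A)** We have $|\mathrm{Cl}_E|\ll|\mathrm{Cl}_E|\,\mathrm{Reg}_E\ll D_E^{1/2+\epsilon}$. For $E'\subset E$,
$$|\mathrm{coker}(\mathrm{Cl}_{E'}\to \mathrm{Cl}_E)|\ll D_E^\epsilon(D_E/D_{E'})^{1/2}.$$
Indeed, the ratio of class numbers satisfies this bound [LWW, proof of Lemma 2.5]. The kernel has bounded order, since it embeds in $H^1(\mathrm{Gal}(L/E'),\mathcal O_L^\times)$ with $L$ the normal closure.

**(B)** $|\mathrm{Cl}_E[2]|\ll D_E^{1/2-1/(2[E:\mathbb Q])+\epsilon}$ [B+].

**(C)** $N_{F,S_3}(Z)\ll D^{1+\epsilon}|\mathrm{Cl}_F[2]|^{2/3}Z\ll D^{4/3+\epsilon}Z$ [LWW, §3].

**(D)** Let $E/E'$ be quadratic. If $M\ge1$ primes of $E'$ of norm at most $D_{E/E'}^{1/25}$ split in $E$, then $|\mathrm{Cl}_E[5]|\ll D_E^{1/2+\epsilon}/M$ [EV, Lemma 2.3].

**(E)** There is $c=c([E:\mathbb Q])$ such that, for $x\ge(2D_E)^c$, the field $E$ has $\gg x/(D_E^c\log x)$ primes of norm at most $x$ [We, TZ].

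**(F)** Fix $F$ and $m\in\{2,3,4\}$. Among $S_m$-extensions of $F$ ordered by discriminant, local conditions at finitely many primes hold with independent limiting probabilities. At $\mathfrak p\nmid6$, the discriminant exponent is $1$ with probability $N\mathfrak p^{-1}+O(N\mathfrak p^{-2})$, and is larger with probability $O(N\mathfrak p^{-2})$ [BSW, Theorem 2].

## 3. Solvable fields with given discriminant

Let $S$ be a finite set of places of $F$ containing the infinite ones. Let $F_S$ be the maximal extension unramified outside $S$, and put $\Gamma=\mathrm{Gal}(F_S/F)$.

**Lemma 3.1.** *Let $\Omega$ be a finite transitive $\Gamma$-set, corresponding to a field $E$. Let $\Lambda$ be either*

* *(a) $\mathbb Z[\Omega]$, in which case put $Q=D_E$; or*
* *(b) $\ker(\mathbb Z[\Omega]\to\mathbb Z[\Omega'])$, for a quotient $\Omega'$ of $\Omega$ corresponding to $E'\subset E$, in which case put $Q=D_E/D_{E'}$.*

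*Let $W$ be a finite quotient module of $\Lambda$, and suppose $S$ contains the places dividing $|W|$. Then*
$$|H^1(\Gamma,W)|\ll e^{O(|S|)}D_E^\epsilon\,Q^{1/2}.$$

The order of $W$ may have several prime factors, and $Q^{1/2}$ still appears only once.

*Proof.* Let $U$ be the group of $S$-units of $F_S$, and write $A^*=\mathrm{Hom}(A,U)$. Then $W^*$ is the Cartier dual of $W$. The global Euler characteristic formula and Poitou–Tate duality [NSW, Ch. VIII] give
$$|H^1(\Gamma,W)|\ll|H^2(\Gamma,W)|\le e^{O(|S|)}|H^1(\Gamma,W^*)|.$$

Let $\Lambda_0=\ker(\Lambda\to W)$. Since $U$ is divisible by $|W|$, the sequence $0\to W^*\to\Lambda^*\to\Lambda_0^*\to0$ is exact. So the kernel of
$$H^1(\Gamma,W^*)\to H^1(\Gamma,\Lambda^*)$$
is a quotient of $H^0(\Gamma,\Lambda_0^*)$ killed by $|W|$. By the $S$-unit theorem for the normal closure of $E$, it has order $e^{O(|S|)}$. It remains to bound the $|W|$-torsion of $H^1(\Gamma,\Lambda^*)$.

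By Shapiro's lemma and [NSW, (8.3.11)], $H^1(\Gamma,\mathbb Z[\Omega]^*)$ is the $S$-class group $\mathrm{Cl}_{E,S}$. This proves (a). In case (b) there is an exact sequence
$$\mathrm{Cl}_{E',S}\to \mathrm{Cl}_{E,S}\to H^1(\Gamma,\Lambda^*)\to H^2(\Gamma,\mathbb Z[\Omega']^*).$$
By the same reference, the $|W|$-torsion of the last group embeds in the sum of the local Brauer groups of $E'$ at places above $S$. It therefore has order $e^{O(|S|)}$. Now apply (A). ∎

### Proof of Theorem 3

We use induction on $n$, for all base fields at once. The case $n=1$ is trivial.

Suppose $F\subsetneq K_1\subsetneq K$. Then $D_{K_1}$ divides $\Delta$, so it takes $O(\Delta^\epsilon)$ values. For each value, induction bounds the number of towers by
$$\Delta^\epsilon(D_{K_1}/D)^{1/2}(\Delta/D_{K_1})^{1/2},$$
as required.

We may therefore fix a primitive solvable group $G$. Such a group has the form $V\rtimes G_0$, acting on $V=\mathbb F_p^r$, with $G_0\subset \mathrm{GL}(V)$ irreducible. Let $S$ consist of the infinite places and those dividing $n!\Delta$. Then $e^{O(|S|)}\ll\Delta^\epsilon$.

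Each field $K$ comes from a surjection $\Gamma\to G$. Let $\rho:\Gamma\to G_0$ be its linear part. A given $\rho$ has at most $n|H^1(\Gamma,V_\rho)|$ lifts to $G$.

Let $E$ be the étale algebra of degree $n-1$ attached to the action of $\rho$ on $\Omega=V\setminus\{0\}$. An affine map has no more fixed points than its linear part. Averaging over its powers shows that it has no more cycles either. Comparing discriminant exponents gives
$$D_E\ \text{ divides }\ c\,\Delta/D \tag{3.1}$$
for an integer $c=c(d,n)$. At the cost of a factor $\Delta^\epsilon$, we may thus fix the discriminants of the factors of $E$ and of their subfields.

**Case 0: $n=2$.** Lemma 3.1(a), with $\Omega$ a point, gives $O(\Delta^\epsilon D^{1/2})$ fields. This suffices because $D\le\Delta/D$.

**Case 1: $G_0$ has two distinct orbits $\Omega_1,\Omega_2$ on $\Omega$.** Let $E_1,E_2$ be the corresponding fields. Both orbits span $V$.

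The action on $\Omega_1$ is therefore faithful, so $E_1$ determines $\rho$ up to $O(1)$ choices. By induction there are $O(\Delta^\epsilon D_{E_1}^{1/2})$ choices of $\rho$. Also $V$ is a quotient of $\mathbb Z[\Omega_2]$, so each $\rho$ has $O(\Delta^\epsilon D_{E_2}^{1/2})$ lifts. Since $D_{E_1}D_{E_2}\le D_E$, we conclude by (3.1).

**Case 2: $G_0$ is transitive on $\Omega$ and $p$ is odd.** Put $\Omega'=\Omega/\{\pm1\}$, with corresponding field $E'$. If $\sigma\in G_0$ acts trivially on $\Omega'$, then $V$ is the union of the $\pm1$-eigenspaces of $\sigma$. Hence $\sigma=\pm1$.

So $E'$ determines $\rho$ up to $O(1)$ choices and a twist by a quadratic character of $\Gamma$. By induction and Lemma 3.1(a), the number of $\rho$ is
$$\ll\Delta^\epsilon(D_{E'}/D)^{1/2}D^{1/2}.$$
The map $[x]\mapsto x$ sends $[x]-[-x]$ to $2x$, so it maps $\ker(\mathbb Z[\Omega]\to\mathbb Z[\Omega'])$ onto $V$. By Lemma 3.1(b), each $\rho$ has $O(\Delta^\epsilon(D_E/D_{E'})^{1/2})$ lifts. The total is $O(\Delta^\epsilon D_E^{1/2})$.

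**Case 3: $G_0$ is transitive on $\Omega$, $p=2$ and $r\ge2$.** By Huppert's theorem [Hu], a solvable doubly transitive group of degree $2^r$ lies in $\mathrm{A\Gamma L}_1(2^r)$. So we may take $V=\mathbb F=\mathbb F_{2^r}$ and $G_0\subset\mathbb F^\times\rtimes\mathrm{Aut}(\mathbb F)$. Put $A=G_0\cap\mathbb F^\times$.

Since $G_0/A$ is cyclic, there are $O(\Delta^\epsilon D^{1/2})$ homomorphisms $\bar\rho:\Gamma\to G_0/A$. Fix one. It makes $A$ a $\Gamma$-module, and it has $O(|H^1(\Gamma,A)|)$ lifts $\rho$.

Let $\Lambda\subset\mathbb Z[\Omega]$ be the submodule of degree zero. The map
$$\Lambda\to A\oplus V,\qquad \sum n_x[x]\mapsto\Big(\big(\textstyle\prod x^{n_x}\big)^{[\mathbb F^\times:A]},\ \sum n_xx\Big)$$
is $G_0$-equivariant. Both components are surjective, and $|A|$ and $|V|$ are coprime, so the map is surjective. For every $\rho$ that comes from a field $K$ being counted, Lemma 3.1(b) and (3.1) give
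$$|H^1(\Gamma,A)|\cdot|H^1(\Gamma,V_\rho)|\ll\Delta^\epsilon(D_E/D)^{1/2}\ll\Delta^\epsilon(\Delta/D^2)^{1/2}. \tag{3.2}$$
Summing over $\rho$ shows that each $\bar\rho$ gives $O(\Delta^\epsilon(\Delta/D^2)^{1/2})$ fields. Summing over $\bar\rho$ completes the proof. ∎

Up to a bounded factor, $D_{K/F}$ is an $a(G)$-full integer. So it takes $O(Z^{1/a(G)})$ values up to $Z$, and we obtain:

**Corollary 3.2.** *For solvable $G$ of degree $n$, we have $N_{F,G}(Z)\ll D^{(n-1)/2+\epsilon}Z^{1/2+1/a(G)+\epsilon}$.*

Primitive quartic extensions fall under Case 3, with $|G_0/A|\le2$. There are then only $O(\Delta^\epsilon|\mathrm{Cl}_F[2]|)$ choices of $\bar\rho$. So (3.2) and (B) give
$$P_4(F,Z)\ll(qZ)^\epsilon q^{3-1/d}Z^{3/2}. \tag{3.3}$$

## 4. Adelic geometry of numbers

Let $\mathbb A$ be the adele ring of $F$. Normalize $|\cdot|_v$ so that the product formula holds, and extend it to $\overline F_v$. Let $\|\cdot\|_v$ be the maximum norm.

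For an idele $t$, put $|t|=\prod_v|t_v|_v$. The *box of size $|t|$* is
$$\mathcal B(t)=\{x\in\mathbb A^r:\|x_v\|_v\le|t_v|_v\text{ for all }v\}.$$
For $\gamma\in \mathrm{GL}_r(\mathbb A)$ and $0\ne x\in F^r$, put $H_\gamma(x)=\prod_v\|\gamma_vx\|_v$. Let $\nu(\gamma,w)$ be the largest number of points of $\gamma F^r$ in a translate of a box of size at most $w$.

**Lemma 4.1.** *Suppose $|\det\gamma|=1$.*

* *(a) For a suitable constant $C$, every box of size at least $Cq$ contains a nonzero point of $\gamma F^r$.*
* *(b) If $H_\gamma\gg1$ on $F^r\setminus\{0\}$, then $\nu(\gamma,w)\ll1+w^r$.*
* *(c) If $H_{\gamma^{-T}}\gg1$ on $F^r\setminus\{0\}$ and $w\gg q^2$, then $\nu(\gamma,w)\ll(w/q)^r$.*

*Proof.* The finite places define a $\mathbb Z$-lattice, and the infinite places define a convex body. The ratio of volume to covolume is $\asymp(|t|/q)^r$. So (a) is Minkowski's theorem.

For (b), cover the box by $O(1+w^r)$ translates of a box of small constant size. Each translate contains at most one point.

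For (c), we may assume that $|t|=w$ and that $w/q^2$ is large. A nonzero point of the dual lattice in the polar body would have $H_{\gamma^{-T}}\ll q^2/w$, so there is none. By transference, all successive minima of the original lattice are $O(1)$. The bound follows. ∎

We record three consequences for $r=1$, where the hypotheses hold by the product formula.

* A translate of a box of size $w$ contains $O(\min(1+w,\ q+w/q))$ points of $F$.
* A fractional ideal $\mathfrak a$ has a fundamental cell of diameter $O((DN\mathfrak a)^{1/d})$.
* If $(\lambda)=\mathfrak a\mathfrak b^2$, then after multiplying $\lambda$ by a square we may assume that
$$\lambda\in\mathfrak a,\quad\text{and all conjugates of }\lambda\text{ are }O((DN\mathfrak a)^{1/d}). \tag{4.1}$$

Now let $h\in \mathrm{GL}_2(\mathbb A)$ with $|\det h|=1$. It acts on binary forms by $(h\phi)(z)=\phi(zh)$. With $h$ understood, write $\|\phi\|_{h,v}=\|h_v\phi\|_v$ and $H(\phi)=\prod_v\|\phi\|_{h,v}$. Put
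$$s=s(h)=\max\big(1,\ \max_\ell H(\ell)^{-2}\big),$$
where $\ell$ runs over the nonzero linear forms over $F$.

**Lemma 4.2.**

* *(a) A quadratic form with nonzero discriminant has $H\gg1$. An irreducible cubic form has $H\gg s^{3/2}$.*
* *(b) $\nu(h,w)\ll1+ws^{1/2}+w^2$.*
* *(c) $\nu(\mathrm{Sym}^2h,w)\ll w^3+w^2s$ if $w\gg1$, and $\nu(\mathrm{Sym}^2h,w)\ll(w/q)^3$ if $w\gg q^2s$.*

*Proof.* The product formula, applied to a nonzero discriminant, gives $H\gg1$.

Suppose $s=1$. A quadratic form $\lambda\ell^2$ also has height $\asymp H(\ell)^2\gg1$. The discriminant form identifies the dual of $\mathrm{Sym}^2$ with $\mathrm{Sym}^2\otimes\det^{-2}$. So Lemma 4.1 gives (b) and (c).

Suppose $s>1$. Take a linear form of least height as a basis vector. By the Iwasawa decomposition we may assume that $h$ is triangular, with diagonal entries of absolute values $s^{-1/2}$ and $s^{1/2}$. Counting one coordinate at a time proves (b) and (c). One extreme coefficient of a cubic form is simply multiplied by an idele of absolute value $s^{3/2}$. This coefficient is nonzero if the form is irreducible, which proves (a). ∎

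We normalize Haar measures so that the integral points have volume $1$ at each finite place, and we use fixed measures at real and complex places. Then
$$\mathrm{vol}(\mathbb A/F)\asymp q,\qquad \mathrm{vol}(\mathbb A^{\times,1}/F^\times)\ll q^{1+\epsilon}. \tag{4.2}$$
On $\mathcal Y=\mathrm{PGL}_2(\mathbb A)/\mathrm{PGL}_2(F)$ we have
$$\mathrm{vol}(\mathcal Y)\asymp q^3,\qquad \mathrm{vol}\{s\ge\sigma\}\ll q^{2+\epsilon}/\sigma\quad(\sigma>1). \tag{4.3}$$
The first estimate holds because $\mathrm{PGL}_2$ has Tamagawa number $2$ and $\zeta_F(2)\asymp1$. The second follows from (4.2) in Iwasawa coordinates, where the measure in the variable $s$ is $ds/s^2$.

## 5. Quartic extensions

### 5.1. The middle range

For a cubic field extension $M/F$, let $\mathcal S(M)\subset M^\times/M^{\times2}$ be the group of classes that have even valuation at every finite place and square norm to $F$.

**Proposition 5.1.** *For $Y\ge1$,*
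$$\sum_{D_{M/F}\le Y}(|\mathcal S(M)|-1)\ll(qY)^\epsilon\big(1+q^{1/2}Y^{-1/12}\big)\big(q^7Y^{5/6}+q^{21/4}Y\big).$$

*Proof.* Put $T=Y^{1/12}$ and $\mathcal E=(qT)^\epsilon(1+q^{1/2}/T)$.

**Step 1: averaging over $\mathcal Y$.** Let $f$ be an irreducible binary cubic form over $F$, taken up to scalars. It defines a cubic field $M_f$ and has a nonzero root vector $\theta\in M_f^2$. Call $f$ *reduced for $h$* if the following hold.

* At each finite $v$, the primitive multiple of $h_vf$ defines the maximal order of $M_f\otimes F_v$ under the Delone–Faddeev correspondence.
* At each infinite $v$, we have $|\mathrm{disc}(h_vf)|_v\ge c_0\|h_vf\|_v^4$, for a small absolute constant $c_0>0$.

For reduced $f$, the product formula gives $H(f)^4\asymp D_{M_f/F}$.

Over $F_v$, cubic forms with the same étale algebra are equivalent up to scalars. So every $f$ is reduced for a set of $h\in \mathrm{PGL}_2(\mathbb A)$ of measure $\gg1$. Its stabilizer in $\mathrm{PGL}_2(F)$ has order at most $3$. By unfolding, the sum in the proposition is $\ll\int_{\mathcal Y}\mathcal N(h)\,dh$, where
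$$\mathcal N(h)=\sum_{\substack{f\text{ reduced for }h\\ D_{M_f/F}\le Y}}(|\mathcal S(M_f)|-1).$$
Fix $h$ with $|\det h|=1$ and $\mathcal N(h)\ne0$. The forms in this sum have $H(f)\ll T^3$. Hence $s\ll T^2$ by Lemma 4.2(a).

**Step 2: small representatives.** This step adapts the method of [B+]. Fix an idele $t$ with finite components $1$ and $|t|=R:=C_1q^2T^2$, where $C_1$ is a large constant. We claim that, for $f$ as above, every class in $\mathcal S(M_f)$ contains $g(\theta)$ for some binary quadratic form $g$ over $F$ with $hg\in\mathcal B(t)$.

The map $g\mapsto g(\theta)$ is an $F$-linear bijection from quadratic forms to $M=M_f$. At a finite place $v$,
$$\|g\|_{h,v}\le|t_v|_v\iff |g(\theta)|_w\le|t_v|_w\|\theta h_v^{-1}\|_w^2\ \text{ for all }w\mid v.$$
Indeed, the primitive multiple of $h_vf$ cuts out $\mathrm{Spec}(\mathcal O_M\otimes\mathcal O_v)$ in $\mathbb P^1_{\mathcal O_v}$ [Wo]. Restricting sections of $\mathcal O(2)$ to this subscheme is an isomorphism, because $\mathcal O(-1)$ has no cohomology. At infinite places the same equivalence holds up to constants, by interpolation at three well-separated roots.

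Gauss's lemma gives $\prod_w\|\theta h_v^{-1}\|_w\asymp H(f)$. Given $\beta$ with even valuations, we want $g(\theta)=\beta\gamma^2$. It suffices to find a nonzero $\gamma\in M$ in a box for $M$ of size $\asymp R^{3/2}H(f)$. Since $D_M^{1/2}\asymp q^3H(f)^2$, Lemma 4.1(a) for $M$ provides one when $C_1$ is large. This proves the claim.

If $g=\lambda\ell^2$, then $g(\theta)$ has the class of $\lambda\in F^\times$. Its norm $\lambda^3$ is a square only if this class is trivial. So nontrivial classes give forms with $\mathrm{disc}\,g\ne0$.

**Step 3: counting $f$ for a fixed $g$.** Fix $g$ with nonzero discriminant and height $H$, where $1\ll H\le R$. Call $f$ *admissible* if it occurs in $\mathcal N(h)$ and $g(\theta)\in\mathcal S(M_f)$. We show that
$$\#\{\text{admissible }f\}\ll\mathcal E\,T^3H^{1/2}\big(1+s^{1/2}T^3/H+T^6/H^2\big). \tag{5.1}$$
The resultant of $f$ and $g$ is a square, so $f\bmod g$ gives a point on a conic. We count these points by a determinant argument in the style of Heath-Brown. Local implied constants in this step equal $1$ at all finite places not dividing $2$.

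*Setup.* Factor $g(z)=\det(\xi,z)\det(\xi',z)$ over its splitting field. The norm condition says that $f(\xi)f(\xi')=y^2$ with $y\in F^\times$. Choose $r,r'$ with
$$r^2=f(\xi),\qquad r'^2=f(\xi'),\qquad rr'=y.$$
For two admissible forms $f_1,f_2$, put
$$\Pi=(r_1r_2'-r_1'r_2)^2=f_1(\xi)f_2(\xi')+f_1(\xi')f_2(\xi)-2y_1y_2 .$$
This is Galois invariant, so $\Pi\in F$. If $\Pi=0$, then $f_1$ and $f_2$ are proportional modulo $g$.

For each $v$, fix an embedding $\overline F\subset\overline F_v$. Choose vectors $\eta=a_v\xi h_v^{-1}$ and $\eta'=a_v'\xi'h_v^{-1}$ over the local splitting field of $g$, of norm $1$ at finite $v$ and of norm $\asymp1$ at infinite $v$. We can scale them so that
$$\|\eta-\eta'\|_v\ll\delta_v:=|\det(\eta,\eta')|_v.$$
Gauss's lemma gives $|a_va_v'|_v\asymp|\det h_v|_v^2/\|g\|_{h,v}$. With the product formula for $\mathrm{disc}\,g=\det(\xi,\xi')^2$, this gives
$$\prod_v\delta_v=\prod_v|a_va_v'|_v\asymp H^{-1}. \tag{5.2}$$
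Let $\mathfrak e$ be the integral ideal with $|\mathfrak e|_v=\delta_v^2$ at finite $v$. Then $N\mathfrak e\ll H^2$.

Write $h_vf=c_vf_v$ with $c_v\in F_v^\times$ and $\|f_v\|_v=1$. Put
$$\rho=a_v^{3/2}r/\sqrt{c_v},\qquad \rho'=(a_v')^{3/2}r'/\sqrt{c_v},$$
with the square roots of $a_v,a_v'$ chosen independently of $f$. Then $\rho^2=f_v(\eta)$ and $\rho'^2=f_v(\eta')$. Define
$$\mu_v=\min_\ell\frac{\|f-g\ell\|_{h,v}}{\|f\|_{h,v}}\le1,\qquad \mu=\prod_v\mu_v^{-1},$$
where $\ell$ runs over linear forms over $F_v$. Since $h_vg$ vanishes at $\eta$ and $\eta'$,
$$|\rho|_v^2,\ |\rho'|_v^2\ll\mu_v,\qquad|\rho^2-\rho'^2|_v\ll\mu_v\delta_v. \tag{5.3}$$
Let $\mathfrak m$ be the integral ideal with $|\mathfrak m|_v=\mu_v$ at finite $v$. The product formula for $y^2$ gives $1\ll H(f)^2H^3\mu^{-2}$. Hence
$$N\mathfrak m\le\mu\ll T^3H^{3/2}. \tag{5.4}$$

*The ideal $\mathfrak m$ is a square away from $\mathfrak e$.* Let $v\nmid\mathfrak e$ and $v\mid\mathfrak m$. We may pass to an unramified extension of $F_v$, since this preserves maximality and the parity of valuations. The vectors $\eta,\eta'$ reduce to distinct points of $\mathbb P^1$. So
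$$\mathrm{ord}_v\mathfrak m=\min(\mathrm{ord}_vf_v(\eta),\mathrm{ord}_vf_v(\eta')),$$
and both points are roots of the reduction of $f_v$.

Let $\theta_1,\theta_2,\theta_3$ be primitive root vectors of $f_v$. Write $h_vg=\pi^jg_v$, with $\pi$ a uniformizer and $g_v$ primitive. Admissibility says that $j+\mathrm{ord}_vg_v(\theta_i)$ lies in twice the value group of the field of that root.

Suppose the reduction of $f_v$ has a multiple root, say at $\eta$. It is then a double root, and maximality forces $\mathrm{ord}_vf_v(\eta)=1$. By the Newton polygon, some root $\theta_1$ generates a ramified quadratic extension and has $\mathrm{ord}_vg_v(\theta_1)=1/2$. This contradicts admissibility.

So the reduction is separable, and we may assume that $\theta_1,\theta_2$ reduce to $\eta,\eta'$ in $\mathbb P^1$. Then $g_v(\theta_3)$ is a unit, so $j$ is even. Therefore $\mathrm{ord}_vf_v(\eta)=\mathrm{ord}_vg_v(\theta_1)$ is even, and likewise for $\eta'$. Thus $\mathrm{ord}_v\mathfrak m$ is even.

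*Types.* Put $e_v=\max(\delta_v,\ |\rho-\rho'|_v\,\mu_v^{-1/2})$. By (5.3),
$$\delta_v\le e_v\ll1,\qquad|\rho-\rho'|_v\le\mu_v^{1/2}e_v,\qquad|\rho+\rho'|_v\ll\mu_v^{1/2}\delta_v/e_v. \tag{5.5}$$
The *type* of $f$ records all the pairs $(\mu_v,e_v)$, exactly at finite places and dyadically at infinite places.

The numbers $\rho,\rho'$ have bounded degree over $F_v$. So at a finite place $e_v$ takes $O(1+\mathrm{ord}_v\mathfrak e)$ values, and only one value if $v\nmid2\mathfrak e$. At an infinite place, $\mu_v$ and $e_v$ each lie in one of $O(\log 2qT)$ dyadic intervals. Hence each $\mathfrak m$ belongs to $O((qT)^\epsilon)$ types.

*Counting one type.* Let $f_1,f_2$ have the same type. The identity
$$2(\rho_1\rho_2'-\rho_1'\rho_2)=(\rho_1-\rho_1')(\rho_2+\rho_2')-(\rho_1+\rho_1')(\rho_2-\rho_2')$$
and (5.5) give
$$|\rho_1\rho_2'-\rho_1'\rho_2|_v\ll\mu_v\delta_v. \tag{5.6}$$

Fix an infinite place $v_0$ and a number $N\ge1$. We divide the type into $O(N)$ classes, in each of which (5.6) improves at $v_0$ by a factor $1/N$. To do this, divide $\rho-\rho'$ and $\rho+\rho'$ by fixed scalars of the sizes in (5.5). This gives a bounded vector in $\mathbb C^2$, whose direction is a fixed Möbius transform of $r/r'=f(\xi)/y$.

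* If $v_0$ is complex, cover the Riemann sphere by $O(N)$ sets of chordal diameter $N^{-1/2}$. Here $|\cdot|_{v_0}$ is the square of the usual modulus.
* If $v_0$ is real, then $r/r'$ lies on a fixed line when $g$ has real roots, and on a fixed circle otherwise. Its transform lies on a circle in the sphere. Cover that circle by $O(N)$ arcs of chordal diameter $1/N$.

The determinant of two bounded vectors is bounded by a constant times the chordal distance between their directions. So these covers give the required classes.

For $f_1,f_2$ in the same class, (5.2) and (5.6) now give
$$\prod_v|\Pi|_v\ll H(f_1)H(f_2)H^3(\mu HN)^{-2}\ll T^6H/(\mu N)^2 .$$
Take $N$ to be a large multiple of $1+T^3H^{1/2}/N\mathfrak m$. The product formula then forces $\Pi=0$.

After scaling, all forms in one class are therefore congruent modulo $g$ to a single form $f_0$. They have the same type, so $\|f\|_{h,v}\ll\|f_0\|_{h,v}$ for all $v$. Thus $f=f_0+g\ell$, with $h\ell$ in a fixed box of size $O(T^3/H)$. By Lemma 4.2(b), the class has $O(1+s^{1/2}T^3/H+T^6/H^2)$ members.

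Finally, $\mathfrak m$ is a square times a divisor of $\mathfrak e$, and it satisfies (5.4). So the total number of classes is
$$\ll(qT)^\epsilon\sum_{\mathfrak m}\Big(1+\frac{T^3H^{1/2}}{N\mathfrak m}\Big)\ll(qT)^\epsilon\big(T^{3/2}H^{3/4}+T^3H^{1/2}\big)\ll\mathcal E\,T^3H^{1/2}.$$
The last step uses $H\ll q^2T^2$. This proves (5.1).

**Step 4: summing over $g$.** Let $n(H)$ count the forms $g$ with $hg\in\mathcal B(t)$, nonzero discriminant, and height in $[H,2H)$.

Since $R\gg q^2s$, Lemma 4.2(c) gives $n(H)\ll q^3T^6$. Alternatively, the ratios $|t_v|_v/\|g\|_{h,v}$ are at least $1$ and have product at most $R/H$. Recording them dyadically at infinite places leaves $O((R/H)^{1+\epsilon})$ possibilities. Each possibility confines $hg$ to a box of size $O(H)$. Therefore
$$n(H)\ll(qT)^\epsilon\min\big(q^3T^6,\ q^2T^2(H^2+Hs)\big).$$
By Step 2 and (5.1),
$$\mathcal N(h)\ll\mathcal E\sum_{\substack{1\ll H\le R\\ H\text{ dyadic}}}n(H)\big(T^3H^{1/2}+s^{1/2}T^6H^{-1/2}+T^9H^{-3/2}\big).$$
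Up to factors $(qT)^\epsilon$, we estimate the three terms as follows.

* The first term contributes $O(q^4T^{10})$.
* For $H\ge s$, our bounds for the other two are largest at $H=q^{1/2}T^2$. They contribute $O(q^{11/4}s^{1/2}T^{11}+q^{9/4}T^{12})$.
* For $H<s$, the other two contribute $O(q^2s^2T^8+q^2sT^{11})=O(q^2sT^{11})$.

Hence
$$\mathcal N(h)\ll\mathcal E\big(q^4T^{10}+q^{9/4}T^{12}+q^{11/4}sT^{11}\big).$$
Integrating over the region $s\ll T^2$ with (4.3) gives
$$\mathcal E\big(q^7T^{10}+q^{21/4}T^{12}+q^{23/4}T^{11}\big).$$
The last term is at most the geometric mean of the first two. ∎

A primitive quartic extension $K/F$ is determined up to conjugacy by its cubic resolvent $M$ and a quadratic extension $M(\sqrt\beta)$ with $N_{M/F}\beta$ a square; see [Ba]. The conductor–discriminant formula gives $D_{K/F}=D_{M/F}D_{M(\sqrt\beta)/M}$.

The squarefree part of the ideal $(\beta)$ has norm a perfect square, and this norm is at most $D_{K/F}/D_{M/F}$. Once the squarefree part is fixed, $\beta$ lies in one coset of $\mathcal S(M)$. So
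$$P_4(F,Z)\ll Z^\epsilon\sum_{D_{M/F}\le Z}(Z/D_{M/F})^{1/2}\,|\mathcal S(M)|. \tag{5.7}$$

Cyclic cubic extensions have square discriminant, so Lemma 3.1(a) gives
$$N_{F,C_3}(Y)\ll(DY)^{1/2+\epsilon}. \tag{5.8}$$
Together with (C), this gives $P_3(F,Y)\ll q^{8/3+\epsilon}Y$. Insert this and Proposition 5.1 in (5.7), and sum dyadically. We obtain
$$P_4(F,Z)\ll(qZ)^\epsilon\big(q^7Z^{5/6}+q^{21/4}Z\big)\qquad(Z\ge q^6). \tag{5.9}$$

### 5.2. The large range

To remove the factor $Z^\epsilon$, we run Bhargava's argument [Bh2] adelically and track the dependence on $F$.

**Proposition 5.2.** *There is an absolute constant $C_2$ such that $P_4(F,Z)\ll q^{3+\epsilon}Z+q^{C_2}Z^{11/12}$.*

*Proof.* It suffices to count the fields with $Z/2<D_{K/F}\le Z$. Put $T=Z^{1/12}$.

Let $\mathbf V$ be the space of pairs $(A,B)$ of ternary quadratic forms, with coordinates $a_{ij},b_{ij}$. It is acted on by
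$$\mathbf G=(\mathrm{GL}_2\times \mathrm{GL}_3)/\{(\lambda^2,\lambda^{-1})\}.$$
We use the following facts [Bh1; BSW, §3]. Over a field, the nondegenerate orbits correspond to quartic étale algebras, and the stabilizers are their automorphism groups. The algebra is that of $\{A=B=0\}\subset\mathbb P^2$, and its cubic resolvent is given by $\det(xA+yB)$. Over $\mathcal O_v$, the maximal order comes from an integral point with the same discriminant. The discriminant transforms by the character $\det_{\mathbf V}$.

Thus each $K$ gives $x_K\in\mathbf V(F)$ and $g_K\in\mathbf G(\mathbb A)$ such that $g_Kx_K$ is integral at finite places and bounded at infinite places, and $|\det_{\mathbf V}g_K|\asymp Z^{-1}$.

*Reduction.* For each of the two matrices in $g_K^{-1}$, acting on row vectors, choose a rational vector of least height. In rank $3$, then choose a vector of least height in the quotient. Change basis accordingly and apply the Iwasawa decomposition. We may then assume that $g_K=tu$, with $t$ diagonal and $u$ lower unipotent.

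Let $\kappa_1,\kappa_2$ and $\lambda_1,\lambda_2,\lambda_3$ be the absolute values of the entries of $t^{-1}$. Put
$$s_0=\kappa_2/\kappa_1,\qquad s_1=\lambda_2/\lambda_1,\qquad s_2=\lambda_3/\lambda_2.$$
Lemma 4.1(a), in ranks $2$ and $3$, gives
$$s_0,s_1,s_2\gg q^{-2},\qquad s_1^2s_2\gg q^{-3}. \tag{5.10}$$
The coordinates of $ux_K$ lie in boxes of sizes comparable to
$$w(a_{ij})=\kappa_1\lambda_i\lambda_j,\qquad w(b_{ij})=\kappa_2\lambda_i\lambda_j.$$
These twelve sizes have product $\asymp Z$.

*Averaging.* All these properties persist, with larger constants, if $tu$ is multiplied on the left by an element of the Borel subgroup that is integral at finite places and near $1$ at infinite places. The resulting set has right Haar measure $\gg1$. Right Haar measure is $J^{-1}dt\,du$, where $J=s_0s_1^2s_2^2$.

The torus and the unipotent group both have dimension $4$. By unfolding and (4.2), the number of fields is
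$$\ll q^{8+\epsilon}\int_{(5.10)}n(s_0,s_1,s_2)\,J^{-1}\,d^\times s_0\,d^\times s_1\,d^\times s_2.$$
Here $n$ is the maximum, over $t$ and $u$ with the given parameters, of the number of $x\in\mathbf V(F)$ that define a primitive quartic field and have $ux$ in the boxes. Since $u$ acts unitriangularly on the coordinates,
$$n\ll\prod_\alpha\big(q+w(\alpha)/q\big).$$

*The main body.* If every $w(\alpha)\ge q^2$, then $n\ll Z/q^{12}$. Write $J=s_0\cdot s_1^2s_2\cdot s_2$. Then (5.10) gives $\int J^{-1}\ll q^{2+3+2}$. So this region contributes $O(q^{3+\epsilon}Z)$.

*The cusp.* Write $\lesssim$ for an inequality up to a constant times an absolute power of $q$. In the remaining region, $w(a_{11})\lesssim1$.

For a primitive field, the two conics have no common rational point and $A$ is nonsingular. So each of the sets
$$\{a_{11},b_{11}\},\qquad\{a_{11},a_{12},a_{13}\},\qquad\{a_{11},a_{12},a_{22}\}$$
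contains a nonzero coordinate of $x$. The first nonzero coordinate in each set is unchanged by $u$, so its box has size $\gg1$. Since $s_i\gtrsim1$, it follows that, if $n\ne0$, then $w(\alpha)\gtrsim1$ for all $\alpha\ne a_{11},a_{12}$. Hence
$$n\lesssim\frac Z{w(a_{11})}+\frac Z{w(a_{11})w(a_{12})}.$$
Direct calculation gives
$$Jw(a_{11})\asymp Ts_0^{1/2}s_1^{2/3}s_2^{4/3},\qquad Jw(a_{11})w(a_{12})\asymp T^2s_1^{1/3}s_2^{2/3}.$$
Also $T^3s_0^{-3/2}\asymp w(a_{13})^2w(a_{22})\gtrsim1$, so $s_0^{1/2}\lesssim T$. Therefore
$$n/J\lesssim ZT^{-1}s_0^{-1/2}s_1^{-1/3}s_2^{-2/3}.$$
The integral of this over (5.10) is $\lesssim Z^{11/12}$. ∎

### 5.3. Proof of Theorem 4

We may assume $C_2\ge1$. There are three ranges.

* If $Z\le q^{6+1/d}$, then (3.3) gives $P_4(F,Z)\ll q^{6-1/(2d)+\epsilon}Z$.
* If $q^{6+1/d}\le Z\le q^{12C_2}$, then (5.9) gives $P_4(F,Z)\ll q^{6-1/(6d)+\epsilon}Z$.
* If $Z\ge q^{12C_2}$, then Proposition 5.2 gives $P_4(F,Z)\ll q^{3+\epsilon}Z$.

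Since $q^2=D$, the theorem follows. ∎

## 6. All primitive solvable extensions

**Proposition 6.1.** *For each $m\ge2$ there is $\delta=\delta(m,d)>0$ such that*
$$P_m(F,Z)\ll D^{m-1-\delta}Z.$$
*If $m\ge5$, then $P_m(F,Z)\ll D^{m-1-\delta}Z^{1-\delta}$.*

*Proof.* **Degrees $2,3,4$.** By (4.1), every quadratic extension being counted is $F(\sqrt\lambda)$ with $\lambda$ in a fixed box of size $O(DZ)$. So $P_2(F,Z)\ll D^{1/2}Z$. Degree $3$ follows from (C) and (5.8). Degree $4$ is Theorem 4.

**Degrees $m\ge6$.** The degree is a prime power $p^r\ge7$, and the group $G$ is affine. A nonidentity affine map moves at least $m(1-1/p)$ points, and its index is at least half this number. So $a(G)\ge3$ unless $m=8$.

For $m=8$, an element of index $2$ would have linear part of order $2$. But the irreducible solvable subgroups of $\mathrm{GL}_3(\mathbb F_2)$ have order $7$ or $21$. Thus $a(G)\ge3$ in all cases. Corollary 3.2 gives $P_m(F,Z)\ll D^{(m-1)/2+\epsilon}Z^{5/6+\epsilon}$.

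**Degree $5$.** We show that $P_5(F,Z)\ll D^3Z^{1-\delta}$. Corollary 3.2 gives $D^{2+\epsilon}Z^{1+\epsilon}$, so only a small saving is needed. We obtain it from (D) and a sieve, as in [EPW].

Let $\eta>0$ be small in terms of $d$. If $D>Z^\eta$, Corollary 3.2 suffices. So assume that $D\le Z^\eta$ and that $Z$ is large.

The group lies in $\mathbb F_5\rtimes\mathbb F_5^\times$. Write $D_{K/F}=ua^2b^3c^4$. Here $u\ll1$ comes from the primes dividing $30$, and $a,b,c$ are the norms of the products of the other primes with inertia of order $2,4,5$ respectively.

Only $O(Z^{1/2-\eta/2+\epsilon})$ discriminants up to $Z$ arise with $bc>Z^\eta$ or $a\le Z^{1/4}$. Theorem 3 handles these. So assume that $bc\le Z^\eta$ and $a>Z^{1/4}$.

Let $\chi$ be the associated character with values in $\mathbb F_5^\times$, and let $E$ be its field. By Lemma 3.1(a), there are at most $Z^{1/2+O(\eta)}$ such characters. Each allows $O(Z^\eta)$ values of $D_{K/F}$. By class field theory, each therefore gives at most $Z^{O(\eta)}|\mathrm{Cl}_E[5]|$ fields $K$.

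If $\chi^2=1$, then $D_E\ll D^2Z^{1/2}$. These characters contribute at most $Z^{3/4+O(\eta)}$ in total.

Now let $\chi$ have order $4$, and let $E'$ be the field of $\chi^2$. Then
$$D_E\le Z^{1+O(\eta)},\qquad D_{E'}\le Z^{O(\eta)},\qquad D_{E/E'}\ge a^2>Z^{1/2}.$$
There are at most $Z^{O(\eta)}$ possible fields $E'$.

Put $P=Z^{1/(50d)}$. Call $\chi$ *good* if at least $P^{1/2}/4$ primes of $F$ of norm at most $P$ split completely in $E$. By (D), the good characters contribute at most $Z^{1+O(\eta)}P^{-1/2}$. By (A), the other characters contribute at most the same amount, provided we show that each $E'$ has at most $Z^{1/2+O(\eta)}P^{-1/2}$ of them.

Fix $E'$ and one character $\chi_0$ in our family belonging to it. Let $\mathfrak a_0$ be the product of the primes not dividing $30$ at which inertia has image of order $2$ under $\chi_0$. Define $\mathfrak a$ in the same way for $\chi$.

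We have $\chi=\chi_0\psi_\lambda$, where $\psi_\lambda$ is the character of $F(\sqrt\lambda)$. Comparing ramification shows that $(\lambda)=\mathfrak a\mathfrak r\mathfrak a_0^{-1}\mathfrak b^2$, where $\mathfrak r$ is integral and $N\mathfrak r\ll Z^\eta$. By (4.1), we may take $\lambda$ in
$$\mathcal L=\{\lambda\in\mathfrak a_0^{-1}:\text{all conjugates have modulus at most }(L/N\mathfrak a_0)^{1/d}\},\qquad L=Z^{1/2+3\eta}.$$

By (E) applied to $E'$, if $\eta$ is small there is a set $\mathcal P$ of at least $P^{1/2}$ primes of $F$ that split in $E'$, have norm at most $P$, and do not divide $30\mathfrak a_0$. At these primes $\chi_0(\mathfrak p)=\pm1$.

For distinct $\mathfrak p,\mathfrak p'\in\mathcal P$, tile by fundamental cells of $\mathfrak p\mathfrak p'\mathfrak a_0^{-1}$. The quadratic symbol sums to zero on each complete cell, so
$$\sum_{\lambda\in\mathcal L}\Big(\frac\lambda{\mathfrak p\mathfrak p'}\Big)\ll L(DP^2/L)^{1/d}\ll L/P.$$
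Since $|\mathcal L|\ll L$ and $|\mathcal P|\ll P$, we obtain
$$\sum_{\lambda\in\mathcal L}\Big(\sum_{\mathfrak p\in\mathcal P}\chi_0(\mathfrak p)\Big(\frac\lambda{\mathfrak p}\Big)\Big)^2\ll L|\mathcal P|.$$
So the inner sum has modulus at most $|\mathcal P|/4$ for all but $O(LP^{-1/2})$ values of $\lambda$. For $\lambda\ne0$, only $O(\log Z)$ of its terms vanish. Outside the exceptional set, at least $|\mathcal P|/4$ terms therefore equal $1$, and $\chi$ is good. Taking $\eta$ small enough completes the proof. ∎

## 7. Proofs of Theorems 1 and 2

Constants may now depend on $k$ and $n$. Consider the pairs $(F,K)$ with $k\subset F\subsetneq K$, where $K/k$ is solvable of degree $n$, the extension $K/F$ is primitive, and $D_{K/k}\le X$. Every solvable $K$ being counted occurs in such a pair. With $m=[K:F]$, we have
$$D_{K/k}=D_{F/k}^mD_{K/F}.$$
Also, $K/k$ is solvable if and only if both $K/F$ and $F/k$ are.

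**The upper bound and the tail.** By Proposition 6.1, a given $F$ occurs in $O(XD_{F/k}^{-1-\delta})$ pairs. By induction on $n$, there are $O(Y)$ solvable $F$ of degree less than $n$ with $D_{F/k}\le Y$. So there are $O(X)$ pairs, which completes the induction. Moreover,
$$\#\{(F,K):D_{F/k}>R\}\ll XR^{-\delta}. \tag{7.1}$$
Proposition 6.1 also gives $c_m(F)\ll D_{F/k}^{m-1-\delta}$, so the series for $c_{k,n}$ converges.

If $\gcd(n,6)=1$, then $m\ge5$. Weaken the exponent of $Z$ in Proposition 6.1 to $1-\delta/(2m)$. Each $F$ then occurs in $O(X^{1-\delta/(2m)}D_{F/k}^{-1-\delta/2})$ pairs. Summing over $F$ proves the last assertion of Theorem 1.

**A fixed $F$.** We claim that the group of $K/k$ contains a transposition for all but $o(X)$ of the pairs with a given $F$.

If $m\ge5$, there are only $o(X)$ pairs in all. Cyclic cubic extensions $K/F$ contribute $o(X)$ by (5.8). For $A_4$-extensions, use (5.7) with $M$ restricted to cyclic fields. By (B),
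$$|\mathcal S(M)|\ll|\mathrm{Cl}_M[2]|\ll_FD_{M/F}^{1/2-\delta'}$$
for some $\delta'>0$. Together with (5.8), this again gives $o(X)$.

There remain the $S_m$-extensions of $F$ with $m\le4$. Their number is $c_m(F)D_{F/k}^{-m}X+o(X)$. Let $\mathfrak p\nmid6$ be a prime of $k$ that splits completely in $F$. Suppose exactly one prime of $F$ above $\mathfrak p$ ramifies in $K$, and that it has discriminant exponent $1$. Then inertia at $\mathfrak p$ is generated by a transposition in the group of $K/k$.

By (F), these events are independent for any finite set of primes $\mathfrak p$, and each has probability $\gg1/N\mathfrak p$. By the Chebotarev density theorem, the sum of these probabilities diverges. So the extensions for which none of the events occurs have density zero. This proves the claim.

**Uniqueness of $F$.** Let $G$ be a transitive group containing a transposition. Join $i$ and $j$ whenever $(ij)\in G$. The connected components are blocks, of some size $m\ge2$, and $G$ contains the full symmetric group of each. So $G=S_m\wr B$, where $B$ is the group induced on the components.

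If $(ij)\in G$, then any block of size at least $2$ that contains $i$ also contains $j$. Otherwise $(ij)$ would fix one point of the block and move another out of it. Hence the components are the only minimal blocks of size at least $2$. A field with group $G$ therefore occurs in exactly one pair $(F,K)$, and $F/k$ has group $B$.

**Conclusion.** Sum over the finitely many $F$ with $D_{F/k}\le R$. Let $X\to\infty$, and then let $R\to\infty$ using (7.1). The fields whose group has no transposition contribute $o(X)$. For a solvable group $G=S_m\wr B$, which forces $m\le4$, we obtain
$$\lim_{X\to\infty}\frac{N_{k,G}(X)}X=\sum_{F/k\text{ with group }B}\frac{c_m(F)}{D_{F/k}^m}.$$
By Shafarevich's theorem [NSW, Ch. IX], the solvable group $B$ occurs over $k$. So the sum is positive, which proves Theorem 2. Summing over $G$ proves Theorem 1. ∎
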